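\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{oldtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title{Simultaneous Prime Values of Many Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

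\begin{abstract}
  Let $n$ be large and let $R \le n - n^{0.99}$. We prove the Bateman--Horn conjecture for every system of $R$ quadratic polynomials in $n$ variables whose quadratic parts avoid an explicit proper Zariski closed set. For general systems the conjecture was known when $n > 9R$, and $n = 2R$ is the square-root barrier for the circle method. We also obtain the corresponding formula in prime variables.
\end{abstract}

\subjclass[2020]{11N32, 11B30, 11H06, 11P55.}

\maketitle

\section{Introduction}
\label{s1}

The study of prime values of polynomials is organized around two conjectures: Hypothesis~H of Schinzel and Sierpi\'nski \cite{ScSi}, and its quantitative form due to Bateman and Horn \cite{BaHo}. We consider their versions for systems of quadratic polynomials in several variables. Let $F_1, \dots, F_R \in \Z[x_1, \dots, x_n]$ have degree two, let $Q_1, \dots, Q_R$ be their quadratic parts, and let $\mathcal B \subset \R^n$ be a box on which every $Q_i$ is positive. Put $\vartheta(m) = \log m$ if $m$ is a prime and $\vartheta(m) = 0$ otherwise, and write
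\[
  \Theta(P) = \sum_{\bx \in P\mathcal B \cap \Z^n} \vartheta(F_1(\bx)) \cdots \vartheta(F_R(\bx)).
\]
When the $F_i$ are irreducible and no two are proportional, the Bateman--Horn conjecture (see \cite[Appendix A]{DeSo}) predicts that
\begin{equation}\label{1.1}
  \Theta(P) = \big( \mathfrak S \vol(\mathcal B) + o(1) \big) P^n \qquad (P \to \infty),
\end{equation}
where
\[
  \mathfrak S = \prod_p \Big( 1 - \frac 1p \Big)^{-R} \, \frac {\#\{ \bx \bmod p : p \nmid F_1(\bx) \cdots F_R(\bx) \}}{p^n}.
\]

The analogue of \eqref{1.1} for linear systems of finite complexity is a theorem of Green, Tao and Ziegler \cite{GrTa, GrTaZi}. Some nonlinear systems of special shape are also understood. These include the patterns $x + G_i(\by)$ of Tao and Ziegler \cite{TaZi}, and a binary norm form accompanied by linear forms, treated by Green and Sawhney \cite{GrSa} and by Achenjang and Woo \cite{AcWo}.

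For systems with no such structure, the known results come from the circle method. Birch \cite{Birc} counted the solutions of $R$ quadratic equations when $n$ is of order $R^2$, and Rydin Myerson \cite{Myer} showed that about $9R$ variables suffice. Building on the latter work, Destagnol, Lyczak and Sofos \cite[Theorem 1.7]{DeLySo} proved a theorem whose quadratic case reads as follows.

\begin{oldtheorem}
  Suppose that $Q_1, \dots, Q_R$ define a smooth complete intersection and that $n > 9R$. Then \eqref{1.1} holds.
\end{oldtheorem}

Kim and Yeon \cite{KiYe} have recently counted the integer zeros of such a system of forms for all $n \ge 4R + 1$. For small $R$, simultaneous prime values were obtained by Heath-Brown and Pierce \cite{HBPi} when $R = 2$ and $n \ge 5$, and by Pierce, Schindler and Wood \cite{PiScWo} when $R = 3$ and $n \ge 10$.

These results on primes rest on showing that all, or almost all, locally represented integer vectors are values of $(F_1, \dots, F_R)$. That approach must fail when $n < 2R$, because the $O(P^n)$ value vectors then form a thin subset of a cube of volume $\asymp P^{2R}$. The same threshold appears if one writes $\Theta(P)$ as an integral over $[0, 1]^R$. Even with square-root cancellation in every exponential sum, the minor arcs are only bounded by $P^{n/2 + R}$, which exceeds the main term when $n < 2R$.

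In this paper we pass that barrier and reduce the number of variables to $R + o(R)$. We assume that the system is \emph{regular}. This is a rank condition on $Q_1, \dots, Q_R$, stated in \S\ref{s2.1}, which defines a nonempty Zariski open set (Lemma \ref{l3}). In particular, only a proportion $O(1/H)$ of the systems with coefficients bounded by $H$ fail to be regular. Throughout, $n_0$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm1}
  Let $A > 0$ be fixed, and suppose that
  \begin{equation}\label{1.2}
    n \ge n_0, \qquad 1 \le R \le n - n^{0.99}.
  \end{equation}
  If $F_1, \dots, F_R$ is a regular system, then
  \[
    \Theta(P) = \mathfrak S \vol(\mathcal B) P^n + O\big( P^n (\log P)^{-A} \big).
  \]
  The product $\mathfrak S$ converges absolutely, and it is positive unless some prime divides every value of $F_1 \cdots F_R$.
\end{theorem}

Condition \eqref{1.2} holds whenever $n \ge R + CR^{0.99}$, for a suitable absolute constant $C$. The system is fixed while $P \to \infty$. This distinguishes Theorem \ref{thm1} from results such as those of Skorobogatov and Sofos \cite{SkSo}, in which one averages over coefficients that are large in terms of the variables.

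We have not optimized the exponent $0.99$. Our value of $n_0$ is very large, so the theorem says nothing new about small $R$. Each polynomial costs the argument one linear equation in $\bx$, and so the method cannot reach $R \ge n$. For $R > n$ the polynomials are also algebraically dependent.

No further variables are needed if the coordinates of $\bx$ are required to be primes as well.

\begin{theorem}\label{thm2}
  Under the hypotheses of Theorem \ref{thm1}, suppose also that $\mathcal B \subset (0, \infty)^n$. Then
  \[
    \sum_{\bx \in P\mathcal B \cap \Z^n} \prod_{k = 1}^n \vartheta(x_k) \prod_{i = 1}^R \vartheta(F_i(\bx)) = \mathfrak S^* \vol(\mathcal B) P^n + O\big( P^n (\log P)^{-A} \big),
  \]
  where $\mathfrak S^*$ is the absolutely convergent product
  \[
    \mathfrak S^* = \prod_p \Big( 1 - \frac 1p \Big)^{-R} \, \frac {\#\{ \bx \bmod p : p \nmid x_1 \cdots x_n F_1(\bx) \cdots F_R(\bx) \}}{(p - 1)^n}.
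  \]
\end{theorem}

An argument of Colliot-Th\'el\`ene and Sansuc \cite{CTSa} turns Theorem \ref{thm1} into a Hasse principle.

\begin{corollary}\label{c1}
  Assume \eqref{1.2}. Let $Q_1, \dots, Q_R$ be a regular system of integral quadratic forms, and let $D_1, \dots, D_R$ be nonzero integers. If the system
  \begin{equation}\label{1.3}
    \xi_i^2 - D_i\eta_i^2 = Q_i(\bx) \ne 0 \qquad (1 \le i \le R)
  \end{equation}
  is soluble in $\R$ and in every $\Q_p$, then it is soluble in $\Q$.
\end{corollary}

For the largest admissible $R$, this is a system of $R$ quadratic equations in $(3 + o(1))R$ variables. The case $R = 2$, $n \ge 5$, $D_i = -1$ was considered in \cite{HBPi}.

\begin{notation}
  The letter $p$ denotes a prime, $\tau$ is the divisor function, $\phi$ is Euler's function, and $e(x) = \exp(2\pi i x)$. We write $|\bx|$ for the Euclidean length, and $L = \log P$, where $P$ is large. A box is a product of compact intervals. A function is $1$-bounded if its values lie in the closed unit disc. A lattice is any subgroup $\Gamma$ of $\Z^n$. Its real span is $\Gamma_\R$, and it is primitive if $\Gamma = \Gamma_\R \cap \Z^n$. We put
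  \[
    N(\Gamma, Y) = \#\{ \bx \in \Gamma : |\bx| \le Y \}.
  \]
  We set $B_i(\bx, \by) = Q_i(\bx + \by) - Q_i(\bx) - Q_i(\by)$ and $B_{\ba} = \sum_i a_iB_i$, so that
  \begin{equation}\label{1.4}
    F_i(\bx + \by) = F_i(\bx) + B_i(\by, \bx) + F_i(\by) - F_i(\mathbf 0).
  \end{equation}
  We assume \eqref{1.2} from now on. Implied constants may depend on $n$, $A$, $\mathcal B$ and the $F_i$, but never on $P$ or on the auxiliary lattices and functions. Those in Theorems \ref{thm1} and \ref{thm2} are ineffective.
\end{notation}

\section{Outline of the method}
\label{s2}

Here we define regularity, state the inequality behind both theorems, and set up its proof. That proof is completed in \S\ref{s4}. The theorems are deduced in \S\ref{s5} and the corollary in \S\ref{s6}.

\subsection{Regular systems}
\label{s2.1}

Consider the following data:
\begin{enumerate}
  \item[(i)] a proper subset $T$ of $\{1, \dots, R\}$, for which we put $\rho = n - |T|$;
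  \item[(ii)] nonzero vectors $\by_i \in \C^n$ $(i \in T)$, which take at most $n^{0.97}$ distinct values;
  \item[(iii)] a subspace $U \subseteq \C^n$ of dimension $\lceil 3\rho/5 \rceil$, with $B_i(\by_i, U) = 0$ for all $i \in T$;
  \item[(iv)] a nonzero vector $\ba \in \C^R$, with $a_i = 0$ for all $i \in T$.
\end{enumerate}
The system is \emph{regular} if, for all such data, the restriction of $B_{\ba}$ to $U \times U$ has rank at least $\rho/10$.

Regularity is unaffected when the $Q_i$ are multiplied by nonzero constants. Taking $T = \emptyset$, we see that it forces $\rank B_{\ba} \ge n/10$ for all $\ba \ne \mathbf 0$. It does not follow from smoothness. For instance, a diagonal system with $R > n/2$ is not regular, as one sees by taking all the $\by_i$ equal to one coordinate vector.

\subsection{Control by a Gowers norm}
\label{s2.2}

Let $X \asymp P^2$ be an integer such that $|F_i(\bx)| \le X$ whenever $|\bx| \le P$. For $f : \Z \to \C$ supported in $[-X, X]$, put $\Delta_hf(u) = f(u + h)\overline{f(u)}$ and
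\[
  \| f \|_k = \bigg( P^{-2k - 2} \sum_{u, h_1, \dots, h_k \in \Z} \Delta_{h_1} \cdots \Delta_{h_k} f(u) \bigg)^{2^{-k}} \qquad (k \ge 2).
\]
Up to a bounded factor, this is the usual Gowers $U^k$ norm on $[-X, X]$. We have $P^{-2} \sum_h \| \Delta_hf \|_k^{2^k} = \| f \|_{k + 1}^{2^{k + 1}}$, so H\"older's inequality gives
\begin{equation}\label{2.1}
  P^{-2} \sum_{|h| \le 2X} \| \Delta_hf \|_k^2 \ll \| f \|_{k + 1}^4.
\end{equation}

\begin{proposition}\label{p1}
  There are $s \ge 2$ and $\delta > 0$, depending only on $n$, with the following property. Let $F_1, \dots, F_R$ be regular, and let $\mathcal K$ be a box inside the ball $|\bx| \le P$. Let $\psi_1, \dots, \psi_n, f_1, \dots, f_R$ be $1$-bounded functions on $\Z$, the $f_i$ being supported in $[-X, X]$. Then
  \[
    \sum_{\bx \in \mathcal K \cap \Z^n} \prod_{k = 1}^n \psi_k(x_k) \prod_{i = 1}^R f_i(F_i(\bx)) \ll P^n L^{n + 3} \Big( \min_i \| f_i \|_s + P^{-\delta} \Big).
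  \]
\end{proposition}

By symmetry, it is enough to prove this with $\| f_1 \|_s$ in place of the minimum. As in the generalized von Neumann theorems of Gowers \cite{Gowe} and of Green and Tao \cite{GrTa}, we remove the other functions by Cauchy's inequality, using shifts of $\bx$ that leave them unchanged. Our shifts are $t\bw$, where $\bw$ is short and $t$ is a large integer. Shifts by multiples of a modulus appear also in Heath-Brown's $q$-analogue of van der Corput's method \cite{HB94}. The successive vectors $\bw_1, \bw_2, \dots$ are chosen orthogonal with respect to certain of the $B_i$, in the spirit of Brauer \cite{Brau}.

Suppose that the $j$th step removes $g_j$ of the functions $f_i$. Then $\bw_j$ has to satisfy $g_1 + \dots + g_{j - 1}$ linear equations to respect the earlier steps. It has to satisfy $(j - 1)g_j$ more to leave the current, already differenced, functions unchanged. If all the $g_j$ are equal, these two numbers agree, and the process stops at $R \approx n/2$. We let the groups shrink instead, taking $g_j$ to be about $1/(10j)$ times the dimension that remains. The second set of equations is then always affordable. Since the harmonic series diverges, the remaining dimension can still be driven down to $n^{0.99}$.

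The price is that $\bw_j$ must be as large as a small power of $P$, while the application to primes tolerates only logarithmic losses. Regularity provides the uniformity that this requires.

\subsection{The differencing process}
\label{s2.3}

Put $j_0 = \lceil n^{0.85} \rceil$ and $\rho_0 = n$, and define
\begin{equation}\label{2.2}
  g_j = \Big\lfloor \frac {\rho_{j - 1}}{10(j + j_0)} \Big\rfloor, \qquad \rho_j = \rho_{j - 1} - g_j \qquad (j \ge 1).
\end{equation}
As long as $j \le n^{0.97}$ and $\rho_{j - 1} > n^{0.99}$, we have $g_j \ge \rho_{j - 1}/(11(j + j_0))$, and hence
\[
  \rho_j \le n \Big( \frac {j_0 + 1}{j + j_0 + 1} \Big)^{1/11}.
\]
The right side is less than $n^{0.99}$ when $j = \lfloor n^{0.97} \rfloor$. So there is a least $J$ with $\rho_J \le n^{0.99}$, and
\begin{equation}\label{2.3}
  J \le n^{0.97}, \qquad 1 \le g_J \le \dots \le g_1 \le \tfrac 1{10}n^{0.15}.
\end{equation}
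Since $g_1 + \dots + g_J \ge \max(R, n/2)$, we may fix partitions
\[
  \{2, \dots, R\} = I_1 \cup \dots \cup I_J, \qquad \{1, \dots, n\} = E_1 \cup \dots \cup E_J,
\]
with $|I_j| \le g_j$ and $|E_j| \le 2g_j$. Empty parts are allowed. We write $I_j^+ = I_j \cup \{1\}$.

For $1 \le j \le J$, let
\[
  V_j = P^{v_j}, \qquad v_j = n^{-0.7}(n/\rho_{j - 1})^{31}.
\]
Using $g_l\rho_{l - 1}^{-31} \le \int_{\rho_l}^{\rho_{l - 1}} u^{-31} \, du$, we find that
\begin{equation}\label{2.4}
  n^{-0.7} \le v_j \le n^{-0.39}, \qquad \sum_{l < j} g_lv_l \le \frac {\rho_{j - 1}v_j}{30}.
\end{equation}

As $\rank B_1 \ge 3$, we can fix $\be_1, \be_2, \be_3 \in \Z^n$ that are pairwise orthogonal for $B_1$ and satisfy $Q_1(\be_k) \ne 0$. They are linearly independent. For $0 \le j \le J$, a \emph{chain of length $j$} is a sequence of nonzero vectors $\bw_1, \dots, \bw_j \in \Z^n$ with $|\bw_l| \le V_l$, such that the lattice
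\begin{equation}\label{2.5}
  \Gamma = \big\{ \bx \in \Z^n : B_i(\bw_l, \bx) = 0 \text{ for all } l \le j \text{ and } i \in I_l^+ \big\}
\end{equation}
contains $\be_1, \be_2, \be_3$. A \emph{weight} for this chain is a function
\[
  \Phi = 1_{\mathcal K} \, \varphi_{j + 1} \cdots \varphi_J
\]
on $\Z^n$. Here $\mathcal K$ is a box inside the ball $|\bx| \le P$, and each $\varphi_l$ is $1$-bounded and depends on $\bx$ only through the numbers
\begin{equation}\label{2.6}
  F_i(\bx), \; B_i(\bw_1, \bx), \dots, B_i(\bw_j, \bx) \quad (i \in I_l), \qquad x_k \quad (k \in E_l).
\end{equation}
For a $1$-bounded $f$ supported in $[-X, X]$, define
\[
  C_j(f) = \sup \frac 1{N(\Gamma, P)} \bigg| \sum_{\bx \in \bx_0 + \Gamma} f(F_1(\bx))\Phi(\bx) \bigg|,
\]
the supremum being over all chains of length $j$, all their weights, and all $\bx_0 \in \Z^n$.

The sum in Proposition \ref{p1} is $O(P^nC_0(f_1))$. In \S\ref{s4} we bound $C_{j - 1}$ in terms of $C_j$, and then estimate $C_J$ directly.

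\section{Lemmas}
\label{s3}

The auxiliary results concern lattices, regular systems, a system of bilinear equations, and the distribution of primes.

\subsection{Lattices}
\label{s3.1}

\begin{lemma}\label{l1}
  Let $\Gamma' \subseteq \Gamma$ be lattices, let $Y > 0$, and let $K$ be fixed. A coset of $\Gamma$ has $O(N(\Gamma, Y))$ points in the ball $|\bx| \le KY$, and these points lie in $O\big( N(\Gamma, Y)/N(\Gamma', Y) \big)$ cosets of $\Gamma'$.
\end{lemma}

\begin{proof}
  Cover the ball by $O(1)$ balls of radius $Y/2$. Taking differences, we see that each contains at most $N(\Gamma, Y)$ points of the coset. Next, a coset of $\Gamma'$ that meets the ball has at least $N(\Gamma', Y)$ points with $|\bx| \le (K + 1)Y$. So the second claim follows from the first.
\end{proof}

In particular, $C_j(f) \ll 1$.

\begin{lemma}\label{l2}
  Let $\Gamma$ be the lattice of common zeros of some integral linear forms, and suppose that the lengths of their nonzero coefficient vectors have product at most $D$. If $1 \le d \le k = \rank \Gamma$, then $\Gamma$ contains a primitive lattice of rank $d$ with a basis of vectors of length $O\big( D^{1/(k - d + 1)} \big)$.
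\end{lemma}

\begin{proof}
  The lattice $\Gamma$ is primitive, so it has the same determinant as its orthogonal lattice. By Hadamard's inequality, this is at most $D$. The successive minima $\lambda_i$ of $\Gamma$ are at least $1$, and so Minkowski's second theorem gives $\lambda_d^{k - d + 1} \ll D$. Intersect $\Z^n$ with the span of $d$ independent vectors of $\Gamma$ of length at most $\lambda_d$. The resulting lattice has a basis of vectors of length at most $d\lambda_d$ (see \cite[Chapter V, Lemma 8]{Cass}).
\end{proof}

\subsection{Properties of regular systems}
\label{s3.2}

\begin{lemma}\label{l3}
  The systems that are not regular form a proper Zariski closed subset of the space $\mathcal V$ of all $R$-tuples of complex quadratic forms in $n$ variables.
\end{lemma}

\begin{proof}
  There are finitely many choices for $T$, and for a partition of $T$ into at most $n^{0.97}$ classes on which $\by_i$ is constant. Fix one. The data $(\by_i)$, $U$, $\ba$, with the vectors taken up to scalars, then range over a projective variety. The equations in (iii) and the inequality $\rank B_{\ba}|_U < \rho/10$ are closed conditions. Hence the set $\mathcal Z$ of systems that admit such data is closed.

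  Given such data, extend $U$ to a subspace $U^*$ of dimension $\rho$ with $B_i(\by_i, U^*) = 0$ for $i \in T$. Restriction to a hyperplane lowers the rank of a symmetric form by at most two, so
  \begin{equation}\label{3.1}
    \rank B_{\ba}|_{U^*} < \rho/10 + 4\rho/5 = 9\rho/10.
  \end{equation}
  The triples $((\by_i), U^*, \ba)$ form a variety of dimension at most $n^{1.97} + \rho|T| + n$. Fix such a triple. For each $i \in T$, the condition $B_i(\by_i, U^*) = 0$ imposes $\rho$ independent linear equations on $B_i$, because $\by_i \ne \mathbf 0$. The linear map $(B_i)_{i \notin T} \mapsto B_{\ba}|_{U^*}$ is onto the space of symmetric forms on $U^*$. In that space the forms of corank at least $k$ have codimension $k(k + 1)/2$. Thus, by \eqref{3.1}, the systems compatible with the triple have codimension at least $\rho|T| + \rho^2/200$. Since $\rho > n^{0.99}$, we obtain
  \[
    \dim \mathcal V - \dim \mathcal Z \ge n^{1.98}/200 - n^{1.97} - n > 0. \qedhere
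  \]
\end{proof}

From now on, $F_1, \dots, F_R$ is a fixed regular system. Call a pair $(T, S)$ \emph{admissible} if $S$ is a primitive lattice, and (i)--(iii) hold for the complex span $U$ of $S$ and some vectors $\by_i \in \Z^n$. For such a pair we write
\[
  d = \rank S = \lceil 3\rho/5 \rceil, \qquad r = \lceil \rho/10 \rceil.
\]

\begin{lemma}\label{l4}
  There is a constant $c \in (0, 1]$ such that the following hold for every admissible pair $(T, S)$ and every $\ba$ with $a_i = 0$ for $i \in T$.
  \begin{enumerate}
    \item[(a)] If $\ba \in \R^R$ and $|\ba| = 1$, then the self-adjoint operator on $S_\R$ that represents $B_{\ba}$ has at least $r$ eigenvalues of modulus at least $c$, counted with multiplicity.
    \item[(b)] If $\ba \in \Z^R$, $q \ge 1$ and $\gcd(\ba, q) = 1$, then the lattice
    \[
      S(\ba, q) = \{ \bw \in S : B_{\ba}(\bw, S) \subseteq q\Z \}
    \]
    has index at least $cq^r$ in $S$.
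  \end{enumerate}
  Moreover, if $p$ is large and $\ba \in \mathbb F_p^R$ is any nonzero vector, then $B_{\ba}$ has rank at least $n/10$ over $\mathbb F_p$.
\end{lemma}

\begin{proof}
  Fix $T$. Consider the real data (ii)--(iv), with $\ba$ and the $\by_i$ of length one and with $U$ given by an orthonormal basis. They form a compact set. On it, the $r$th largest singular value of the Gram matrix of $B_{\ba}$ is continuous, and it is positive by regularity. This proves (a).

  Regularity is a first-order statement about the field $\C$, with integer parameters. By the Lefschetz principle, it holds over $\overline{\Q}_p$ for every $p$, and over $\overline{\mathbb F}_p$ for all $p$ greater than some $p_0$. The case $T = \emptyset$ gives the last assertion of the lemma.

  Now consider the data (ii)--(iv) with entries in $\Z_p$, where $\ba$ and the $\by_i$ are nonzero modulo $p$, and where $U$ is given by a basis that is independent modulo $p$. They again form a compact set, on which the $r \times r$ minors of the Gram matrix have no common zero. Hence one of these minors always has valuation at most some $\kappa_p$. We may take $\kappa_p = 0$ for $p > p_0$.

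  In (b) we may assume that the $\by_i$ are primitive vectors. As $S$ is primitive, the last paragraph applies to each $p \mid q$. Let $m_1 \mid m_2 \mid \dots \mid m_d$ be the invariant factors of the Gram matrix of $B_{\ba}$ in a basis of $S$. Then $m_1 \cdots m_r$ is the greatest common divisor of its $r \times r$ minors, and so
  \[
    [S : S(\ba, q)] = \prod_{k \le d} \frac q{\gcd(q, m_k)} \ge \prod_{k \le r} \frac q{\gcd(q, m_k)} \ge q^r \prod_{p \le p_0} p^{-\kappa_p}. \qedhere
  \]
\end{proof}

\subsection{A system of bilinear equations}
\label{s3.3}

As in Birch's work \cite{Birc}, differencing leads to bilinear equations. We need an upper bound of the expected order for the number of their solutions, uniformly in the lattices involved.

\begin{lemma}\label{l5}
  Let $(T, S)$ be admissible, and let $I \subseteq \{1, \dots, R\} \setminus T$ have $m \ge 1$ elements. Let $V \ge 1$, suppose that $S$ has a basis $\bs_1, \dots, \bs_d$ with $|\bs_k| \ll V^{1/2}$, and suppose that
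  \begin{equation}\label{3.2}
    r \ge 12m^2, \qquad V^{2m} \le P, \qquad V^{r/4} \ge (PV)^m.
  \end{equation}
  Let $\Gamma$ be a lattice containing $S$, and put $\Gamma_{\bw} = \{ \bx \in \Gamma : B_i(\bw, \bx) = 0 \text{ for all } i \in I \}$. Then
  \[
    \sum_{\bw \in S, \; |\bw| \le V} N(\Gamma_{\bw}, P) \ll (PV)^{-m} N(S, V) N(\Gamma, P).
  \]
\end{lemma}

\begin{proof}
  Choose $\bw$ uniformly at random from the points of $S$ with $|\bw| \le V$. We must show that
  \[
    \nu(\bw) = (PV)^m N(\Gamma_{\bw}, P)/N(\Gamma, P)
  \]
  has mean $O(1)$. Trivially, $\nu(\bw) \le (PV)^m$.

  Define $M_{\bw} : S_\R \to \R^m$ by $M_{\bw}\bx = (B_i(\bw, \bx))_{i \in I}$. In this proof, all vectors $\ba$ are supported on $I$. Let $\sigma(\bw)$ be the minimum, over real $\ba$ with $|\ba| = 1$, of the norm of the functional $B_{\ba}(\bw, \cdot)$ on $S_\R$. When $\sigma(\bw) > 0$, the group $\Z^m/M_{\bw}S$ is finite. We denote its exponent by $q(\bw)$, and put
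  \[
    Y(\bw) = \max\big( q(\bw), V/\sigma(\bw) \big).
  \]
  When $\sigma(\bw) = 0$, we put $q(\bw) = Y(\bw) = \infty$.

  \smallskip
  \noindent\emph{Step 1: a pointwise bound.} Suppose that $\sigma = \sigma(\bw) > 0$, and write $q = q(\bw)$. The matrix of $M_{\bw}$ in the basis $(\bs_k)$ has integer entries of size $O(V^{3/2})$. Since $q$ divides all its $m \times m$ minors,
  \begin{equation}\label{3.3}
    q \ll V^{3m/2}.
  \end{equation}
  By Cramer's rule and \eqref{3.2}, the kernel of $M_{\bw}$ is spanned by vectors of $S$ of length $\ll V^{(3m + 1)/2} \le P$.

  Let $\bu \in q\Z^m$ with $|\bu| \le \sigma P$. Then $\bu$ has a preimage in $S$, and also a preimage in $S_\R$ of length at most $P$. Their difference lies in the kernel. Subtracting an integer combination of the spanning vectors, we obtain a preimage in $S$ of length $O(P)$. There are $\gg (\sigma P/q)^m$ such $\bu$, and their preimages lie in distinct cosets of $\Gamma_{\bw}$. Lemma \ref{l1} therefore gives
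  \begin{equation}\label{3.4}
    \nu(\bw) \ll (qV/\sigma)^m \le Y(\bw)^{2m}.
  \end{equation}

  \smallskip
  \noindent\emph{Step 2: small values of $\sigma$.} Let $1 \le y \le V^{1/2}$. Take a $y^{-1}$-net of $O(y^m)$ points on the unit sphere of $\R^m$. If $\sigma(\bw) < V/y$, then $B_{\ba}(\bw, \cdot)$ has norm $O(V/y)$ for some $\ba$ in the net. By Lemma \ref{l4}(a), $r$ specified coordinates of $\bw$, in an orthonormal eigenbasis for $B_{\ba}$, are then $O(V/y)$.

  Attach to each such $\bw$ a fundamental parallelepiped of $S$. Its diameter is $\ll V^{1/2} \le V/y$. Comparing volumes, we find that there are $O(V^dy^{-r}/\det S)$ such $\bw$ for each $\ba$. By Blichfeldt's principle, $N(S, V) \gg V^d/\det S$. Hence
  \begin{equation}\label{3.5}
    \Pr\big( \sigma(\bw) < V/y \big) \ll y^{m - r}.
  \end{equation}

  \smallskip
  \noindent\emph{Step 3: large values of $q$.} Let $q \ge 2$ be an integer. If $q(\bw) = q$, then $\Z^m/M_{\bw}S$ has a character of order $q$. Thus $\bw \in S(\ba, q)$ for some $\ba$ modulo $q$ with $\gcd(\ba, q) = 1$.

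  Fix $\ba$, and let $S_k$ be the group generated by $S(\ba, q)$ and $\bs_1, \dots, \bs_k$. Put $n_k = [S_k : S_{k - 1}]$. Then $n_k \le q$, and $n_1 \cdots n_d \ge cq^r$ by Lemma \ref{l4}(b). Write $H = \min(q, \lceil V^{1/2} \rceil) = q^\theta$, where $0 \le \theta \le 1$. The vectors $\sum_k b_k\bs_k$, with integers $0 \le b_k < \min(n_k, H)$, have length $O(V)$ and are distinct modulo $S(\ba, q)$. Their number is
  \[
    \prod_k \min(n_k, H) \ge \prod_k n_k^\theta \ge cH^r.
  \]
  By Lemma \ref{l1}, it follows that $N(S(\ba, q), V) \ll H^{-r}N(S, V)$. Summing over $\ba$, we get
  \begin{equation}\label{3.6}
    \Pr\big( q(\bw) = q \big) \ll q^m \big( q^{-r} + V^{-r/2} \big).
  \end{equation}

  \smallskip
  \noindent\emph{Step 4: conclusion.} By \eqref{3.3}, \eqref{3.5}, \eqref{3.6} and the inequality $r \ge 12m^2$,
  \[
    \Pr\big( Y(\bw) > y \big) \ll y^{m + 1 - r} + V^{3m(m + 1)/2 - r/2} \ll y^{-r/2} \qquad (1 \le y \le V^{1/2}).
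  \]
  As $r/2 > 2m$, a dyadic decomposition and \eqref{3.4} show that the $\bw$ with $Y(\bw) \le V^{1/2}$ contribute $O(1)$ to the mean of $\nu$. The others contribute $O((PV)^mV^{-r/4})$, which is $O(1)$ by \eqref{3.2}.
\end{proof}

\subsection{Results from prime number theory}
\label{s3.4}

Following Tao and Ter\"av\"ainen \cite{TaTe}, we compare the primes with the Cram\'er model
\[
  \Lambda_z(u) = \prod_{p < z} \frac p{p - 1} 1_{p \nmid u}, \qquad z = \exp\big( (\log X)^{1/10} \big).
\]
Note that $\Lambda_z(u) \ll L$.

\begin{lemma}\label{l6}
  For fixed $k \ge 2$ and $A > 0$, one has $\| (\vartheta - \Lambda_z)1_{[1, X]} \|_k \ll L^{-A}$.
\end{lemma}

\begin{proof}
  Let $\Lambda$ be von Mangoldt's function, and let $\Lambda_{\mathrm{Siegel}}$ be the model of \cite[Definition 2.1]{TaTe}. Using the inverse theorem of Leng, Sah and Sawhney \cite{LeSaSa}, Leng \cite[\S5]{Leng} proved that
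  \[
    \| \Lambda - \Lambda_{\mathrm{Siegel}} \|_{U^k[X]} \ll \exp\big( -(\log X)^{c_k} \big)
  \]
  for some $c_k > 0$. The function $\Lambda_{\mathrm{Siegel}}$ equals $\Lambda_z$ unless there is an exceptional character. If there is one, of conductor $q$, then \cite[Theorem 2.5]{TaTe} gives $\| \Lambda_{\mathrm{Siegel}} - \Lambda_z \|_{U^k[X]} \ll q^{-c_k'}$ with $c_k' > 0$. By Siegel's theorem, $q$ exceeds any fixed power of $L$. Finally, on $[1, X]$ the function $\Lambda - \vartheta$ is $O(L)$ and is supported on $O(X^{1/2})$ integers, so its norm is $O(LX^{-2^{-k - 1}})$.
\end{proof}

We also need the fundamental lemma of the sieve; see \cite[Lemma 6.3]{IwKo}.

\begin{lemma}\label{l7}
  Let $(\alpha_u)$ be a finitely supported sequence of nonnegative reals, and let $Z > 0$. For squarefree $q$, write $\sum_{q \mid u} \alpha_u = \gamma(q)Z + r_q$. Suppose that $\gamma$ is a fixed multiplicative function with $0 \le \gamma(p) < 1$ and $\gamma(p) \ll 1/p$. Then, for $D \ge z \ge 2$,
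  \[
    \sum_{u : \; p \mid u \Rightarrow p \ge z} \alpha_u = Z \prod_{p < z} (1 - \gamma(p)) \big( 1 + O\big( e^{-\log D/\log z} \big) \big) + O\bigg( \sum_{\substack{q \le D\\ q \text{ squarefree}}} |r_q| \bigg).
  \]
\end{lemma}

\section{Proof of Proposition \ref{p1}}
\label{s4}

In this section, $f$ denotes any $1$-bounded function supported in $[-X, X]$. One step of the differencing process is expressed by the following inequality.

\begin{proposition}\label{p2}
  For $1 \le j \le J$, one has
  \[
    C_{j - 1}(f)^4 \ll P^{-2} + L^3P^{-2} \sum_{|h| \le 2X} C_j(\Delta_hf)^2.
  \]
\end{proposition}

\begin{proof}
  Fix a chain $\bw_1, \dots, \bw_{j - 1}$ with lattice $\Gamma$, a coset $\bx_0 + \Gamma$, and a weight $\varphi_j\Phi'$, where $\Phi' = 1_{\mathcal K} \, \varphi_{j + 1} \cdots \varphi_J$. We must estimate
  \[
    \Sigma = \sum_{\bx \in \bx_0 + \Gamma} f(F_1(\bx))\varphi_j(\bx)\Phi'(\bx).
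  \]
  Write
  \[
    V = V_j, \qquad m = |I_j^+|, \qquad T = I_1 \cup \dots \cup I_{j - 1}, \qquad \rho = n - |T|.
  \]
  Then $T$ is disjoint from $I_j^+$, and $\rho \ge \rho_{j - 1} > n^{0.99}$.

  \smallskip
  \noindent\emph{Step 1: the lattice of shifts.} Let $\Gamma'$ consist of the vectors $\bw \in \Gamma$ whose coordinates indexed by $E_j$ vanish, and which satisfy
  \begin{equation}\label{4.1}
    B_i(\bw_l, \bw) = 0 \quad (i \in I_j, \; l < j), \qquad B_i(\be_k, \bw) = 0 \quad (i \in I_j^+, \; k \le 3).
  \end{equation}
  Thus $\Gamma'$ is cut out of $\Z^n$ by the $|T|$ equations $B_i(\bw_l, \bw) = 0$ with $l < j$ and $i \in I_l$, together with at most
  \[
    (j - 1) + 2g_j + (j - 1)g_j + 3(g_j + 1) = (j + 4)g_j + j + 2 \le \rho/6
  \]
  others. Here we used \eqref{2.2} and \eqref{2.3}. Hence $\rank \Gamma' \ge 5\rho/6$.

  At most $g_l + 1 + g_j \le 3g_l$ of the equations involve $\bw_l$. Those that involve no $\bw_l$ have bounded coefficients. By \eqref{2.4}, the lengths of the nonzero coefficient vectors therefore have product
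  \[
    \ll \prod_{l < j} V_l^{3g_l} \le V^{\rho/10}.
  \]
  We apply Lemma \ref{l2} with $d = \lceil 3\rho/5 \rceil$, noting that $\rank \Gamma' - d + 1 \ge \rho/5$. It yields a primitive lattice $S \subseteq \Gamma'$ of rank $d$, with a basis of vectors of length $O(V^{1/2})$.

  The pair $(T, S)$ is admissible: take $\by_i = \bw_l$ for $i \in I_l$, and recall that $J \le n^{0.97}$. We also have $m \le n^{0.15}$, $r \ge n^{0.99}/10$ and $n^{-0.7} \le v_j \le n^{-0.39}$, and these bounds imply \eqref{3.2}. Lemma \ref{l5} with $I = I_j^+$ now gives
  \begin{equation}\label{4.2}
    \sum_{\bw \in S, \; |\bw| \le V} N(\Gamma_{\bw}, P) \ll (PV)^{-m}N(S, V)N(\Gamma, P).
  \end{equation}
  If $\bw \in S$ and $0 < |\bw| \le V$, then \eqref{4.1} shows that $\bw_1, \dots, \bw_{j - 1}, \bw$ is a chain. Its lattice is $\Gamma_{\bw}$.

  \smallskip
  \noindent\emph{Step 2: Cauchy's inequality.} Let $t$ be an integer with $2P/V \le t \le 4P/V$. Call two points $\bx, \bx'$ of $(\bx_0 + \Gamma) \cap \mathcal K$ equivalent if
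  \[
    \bx' - \bx \in tS, \qquad F_i(\bx') = F_i(\bx) \quad (i \in I_j).
  \]
  By \eqref{2.6} and the definition of $\Gamma'$, the function $\varphi_j$ is constant on each class.

  By Lemma \ref{l1}, we have $N(tS, P) \gg N(S, V)$, and our points lie in $O(N(\Gamma, P)/N(S, V))$ cosets of $tS$. On one such coset each $F_i$ is constant modulo $t$, so it takes $O(P^2/t) = O(PV)$ values at our points. The number of classes is thus $O\big( (PV)^{m - 1}N(\Gamma, P)/N(S, V) \big)$.

  Equivalent points differ by $t\bw$, where $\bw \in S$ and $|\bw| \le V$. Their values under $F_1$ differ by a multiple $h$ of $t$. Cauchy's inequality over the classes gives
  \begin{equation}\label{4.3}
    |\Sigma|^2 \ll \frac {(PV)^{m - 1}N(\Gamma, P)}{N(S, V)} \sum_{\bw \in S, \; |\bw| \le V} \; \sum_{|h| \le 2X, \; t \mid h} |\Sigma(\bw, h)|,
  \end{equation}
  where
  \[
    \Sigma(\bw, h) = \sum_{\bx} (\Delta_hf)(F_1(\bx)) \, \Phi'(\bx + t\bw)\overline{\Phi'(\bx)}.
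  \]
  The last sum is over the points $\bx \in \bx_0 + \Gamma$ with
  \begin{equation}\label{4.4}
    F_1(\bx + t\bw) = F_1(\bx) + h, \qquad F_i(\bx + t\bw) = F_i(\bx) \quad (i \in I_j).
  \end{equation}

  Suppose that $\bw \ne \mathbf 0$. By \eqref{1.4}, the conditions \eqref{4.4} prescribe the values $B_i(\bw, \bx)$ for $i \in I_j^+$. So they define a coset of $\Gamma_{\bw}$ or the empty set. By \eqref{1.4} again, $F_i(\bx + t\bw)$ is determined by $F_i(\bx)$ and $B_i(\bw, \bx)$, for every $i$. The linear functions in \eqref{2.6} change only by constants under the shift, and $\mathcal K \cap (\mathcal K - t\bw)$ is a box or is empty. Hence $\Phi'(\bx + t\bw)\overline{\Phi'(\bx)}$ either vanishes or is a weight for the extended chain, and
  \[
    |\Sigma(\bw, h)| \le N(\Gamma_{\bw}, P) \, C_j(\Delta_hf).
  \]
  When $\bw = \mathbf 0$, only $h = 0$ occurs. For every $\bw$, Lemma \ref{l1} bounds the term $h = 0$ by $O(N(\Gamma_{\bw}, P))$. Inserting these estimates and \eqref{4.2} into \eqref{4.3}, and taking the supremum, we obtain
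  \begin{equation}\label{4.5}
    C_{j - 1}(f)^2 \ll \frac 1{PV} \bigg( 1 + \sum_{0 < |h| \le 2X, \; t \mid h} C_j(\Delta_hf) \bigg).
  \end{equation}

  \smallskip
  \noindent\emph{Step 3: the average over $t$.} There are $\gg P/V$ choices for $t$. Averaging \eqref{4.5} over them gives
  \[
    C_{j - 1}(f)^2 \ll P^{-1} + P^{-2} \sum_{0 < |h| \le 2X} \tau(|h|) \, C_j(\Delta_hf).
  \]
  The proposition follows by Cauchy's inequality, since $\sum_{h \le 2X} \tau(h)^2 \ll P^2L^3$.
\end{proof}

Next we show that
\begin{equation}\label{4.6}
  C_J(f) \ll L^{n + 3}\| f \|_2.
\end{equation}
A weight for a chain of length $J$ is simply the indicator function of a box $\mathcal K$. The lattice $\Gamma$ of the chain contains $\Z\be_1 + \Z\be_2 + \Z\be_3$. By Lemma \ref{l1}, the set $(\bx_0 + \Gamma) \cap \mathcal K$ lies in $O(P^{-3}N(\Gamma, P))$ cosets of this sublattice. It thus suffices to bound the sum over one such coset by $O(P^3L^{n + 3}\| f \|_2)$.

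Write the points of the coset as $\bx = \bx_1 + y_1\be_1 + y_2\be_2 + y_3\be_3$, with $\bx_1 \in \mathcal K$. Those in $\mathcal K$ have $|y_k| \le KP$ for a constant $K$. By the orthogonality of the $\be_k$,
\[
  F_1(\bx) = F_1(\bx_1) + \sum_{k = 1}^3 G_k(y_k), \qquad G_k(y) = Q_1(\be_k)y^2 + b_ky,
\]
with integers $b_k \ll P$. For $\bx \in \Z^n$, we have $1_{\mathcal K}(\bx) = \int_{[0, 1]^n} W(\boldsymbol\theta)e(\boldsymbol\theta \cdot \bx) \, d\boldsymbol\theta$. Here $W$ is a product of $n$ geometric sums, so that $\int |W| \ll L^n$. Therefore the sum over the coset is
\begin{equation}\label{4.7}
  \ll L^n \sup_{\beta_1, \beta_2, \beta_3} \int_0^1 |\widehat f(\alpha)| \prod_{k = 1}^3 \bigg| \sum_{|y| \le KP} e(\alpha G_k(y) + \beta_ky) \bigg| \, d\alpha,
\end{equation}
where $\widehat f(\alpha) = \sum_u f(u)e(-\alpha u)$.

We have $\int_0^1 |\widehat f|^4 = P^6\| f \|_2^4$. Also,
\[
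  G_k(y) - G_k(y') = (y - y')\big( Q_1(\be_k)(y + y') + b_k \big).
\]
This difference is $O(P^2)$. It vanishes for $O(P)$ pairs $y, y'$, and it takes a value $h \ne 0$ at most $2\tau(|h|)$ times. Hence each exponential sum in \eqref{4.7} has fourth moment $O(P^2L^3)$. By H\"older's inequality, \eqref{4.7} is $O(P^3L^{n + 9/4}\| f \|_2)$, and \eqref{4.6} follows.

Finally, put $\delta_j = 2^{j - J}$. We claim that
\[
  C_j(f) \ll L^{n + 3}\big( \| f \|_{J - j + 2} + P^{-\delta_j} \big) \qquad (0 \le j \le J).
\]
For $j = J$ this follows from \eqref{4.6}. If it holds for some $j \ge 1$ and all $f$, then Proposition \ref{p2} and \eqref{2.1} give
\[
  C_{j - 1}(f)^4 \ll L^{2n + 9}\big( \| f \|_{J - j + 3}^4 + P^{-2\delta_j} \big),
\]
which implies the claim for $j - 1$. The case $j = 0$ is Proposition \ref{p1}, with $s = J + 2$ and $\delta = 2^{-J}$. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}
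\label{s5}

We treat the two theorems together. For Theorem \ref{thm1}, put $\lambda(u) = 1$ and $\beta_q(b) = 1/q$. For Theorem \ref{thm2}, put $\lambda = \vartheta$ and $\beta_q(b) = 1_{\gcd(b, q) = 1}/\phi(q)$. Write $\lambda(\bx) = \prod_k \lambda(x_k)$ and $F = F_1 \cdots F_R$. After rescaling $P$ and $\mathcal B$, we may assume that $\mathcal B$ lies in the unit ball. For large $P$, we then have $1 \le F_i(\bx) \le X$ on $P\mathcal B$.

We replace the factors $\vartheta(F_i(\bx))$ by $\Lambda_z(F_i(\bx))$ one at a time. Each replacement produces an error sum that contains the function $(\vartheta - \Lambda_z)1_{[1, X]}$. All the functions in that sum are $O(L)$, so after normalizing them we can apply Proposition \ref{p1}. Lemma~\ref{l6}, with $A + 2n + R + 3$ in place of $A$, then gives
\begin{equation}\label{5.1}
  \sum_{\bx \in P\mathcal B} \lambda(\bx) \prod_i \vartheta(F_i(\bx)) = \prod_{p < z} \Big( 1 - \frac 1p \Big)^{-R} \sum_{\substack{\bx \in P\mathcal B\\ p \mid F(\bx) \Rightarrow p \ge z}} \lambda(\bx) + O\big( P^nL^{-A} \big).
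\end{equation}
We shall evaluate the sum on the right by Lemma \ref{l7}, with $Z = \vol(\mathcal B)P^n$, $D = P^{1/4}$ and
\[
  \gamma(q) = \sum_{\substack{\bb \bmod q\\ q \mid F(\bb)}} \beta_q(b_1) \cdots \beta_q(b_n).
\]
This function is multiplicative. In either theorem, the singular series is $\prod_p (1 - 1/p)^{-R}(1 - \gamma(p))$.

Let $p$ be large. The last assertion of Lemma \ref{l4} and the usual bound for Gauss sums give
\[
  p^{-n} \bigg| \sum_{\bx \bmod p} e\Big( \frac {a_1F_1(\bx) + \dots + a_RF_R(\bx) + \bb \cdot \bx}p \Big) \bigg| \le p^{-n/20} \le p^{-2},
\]
unless $\ba$ and $\bb$ both vanish modulo $p$. Hence each of $x_1, \dots, x_n, F_1, \dots, F_R$ vanishes on a proportion $p^{-1} + O(p^{-2})$ of $\mathbb F_p^n$, and any two of them vanish together on a proportion $O(p^{-2})$. In both cases, inclusion and exclusion yields
\begin{equation}\label{5.2}
  \gamma(p) = R/p + O\big( p^{-2} \big).
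\end{equation}
So the singular series converges absolutely, and it vanishes only if $\gamma(p) = 1$ for some $p$. In that event the sum on the right of \eqref{5.1} is zero for large $P$, and the proof is finished. We may therefore assume that $\gamma(p) < 1$ for all $p$.

It remains to bound the remainders $r_q$. Let
\[
  \mathcal E(q) = \max_b \max_{\mathcal I} \bigg| \sum_{\substack{u \in \mathcal I\\ u \equiv b \bmod q}} \lambda(u) - \beta_q(b)|\mathcal I| \bigg|,
\]
where $\mathcal I$ runs over the $n$ intervals whose product is $P\mathcal B$. For $q \le D$, both terms inside the absolute value are $O(PL/q)$. It follows that
\[
  \sum_{\substack{\bx \in P\mathcal B\\ \bx \equiv \bb \bmod q}} \lambda(\bx) = \beta_q(b_1) \cdots \beta_q(b_n)Z + O\big( \mathcal E(q)(PL/q)^{n - 1} \big).
\]
The polynomial $F$ has $O(p^{n - 1})$ zeros modulo $p$. So it has at most $\tau(q)^Kq^{n - 1}$ zeros modulo a squarefree $q$, for some constant $K$, and
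\[
  r_q \ll \tau(q)^K(PL)^{n - 1}\mathcal E(q).
\]
For every fixed $A'$, we have $\sum_{q \le D} \mathcal E(q) \ll PL^{-A'}$. This is trivial when $\lambda = 1$, and it follows from the Bombieri--Vinogradov theorem when $\lambda = \vartheta$. Since $\mathcal E(q) \ll PL/q$, Cauchy's inequality gives
\[
  \sum_{\substack{q \le D\\ q \text{ squarefree}}} |r_q| \ll (PL)^{n - 1} \bigg( PL \sum_{q \le D} \frac {\tau(q)^{2K}}q \bigg)^{1/2} \big( PL^{-A'} \big)^{1/2} \ll P^nL^{-A - R},
\]
provided that $A'$ is large enough.

We have $\log D/\log z \gg L^{9/10}$. By Lemma \ref{l7}, the right side of \eqref{5.1} is therefore
\[
  \vol(\mathcal B)P^n \prod_{p < z} \Big( 1 - \frac 1p \Big)^{-R}(1 - \gamma(p)) + O\big( P^nL^{-A} \big).
\]
By \eqref{5.2}, completing the product introduces an error $O(P^n/z)$. This proves both theorems. \qed

\section{Systems of conics}
\label{s6}

We now prove Corollary \ref{c1}, by the method of \cite{CTSa}. Let $\bx_\infty$ and $\bx_p$ be the $\bx$-components of solutions of \eqref{1.3} over $\R$ and $\Q_p$. By homogeneity, we may assume that $\bx_p \in \Z_p^n$. Let $\mathcal P$ consist of the primes $p \le 2R$, the primes dividing some $D_i$, and the primes dividing all the coefficients of some $Q_i$.

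Put $M = \prod_{p \in \mathcal P} p^k$, and choose $\bx_0 \in \Z^n$ with $\bx_0 \equiv \bx_p \pmod {p^k}$ for all $p \in \mathcal P$. We take $k$ larger than all the valuations $\operatorname{ord}_p Q_i(\bx_p)$ with $p \in \mathcal P$. We also take it so large that $Q_i(\bx)/Q_i(\bx_p)$ is the square of a $p$-adic unit whenever $p \in \mathcal P$ and $\bx \equiv \bx_0 \pmod M$. Define
\[
  c_i = \operatorname{sgn}(Q_i(\bx_\infty)) \prod_{p \in \mathcal P} p^{\operatorname{ord}_p Q_i(\bx_p)}, \qquad F_i(\by) = c_i^{-1}Q_i(\bx_0 + M\by).
\]
The $F_i$ have integer coefficients. Their quadratic parts $c_i^{-1}M^2Q_i$ form a regular system, and are positive on a small box about $\bx_\infty$.

No prime of $\mathcal P$ divides any value of an $F_i$. If $p \notin \mathcal P$, then $F_1 \cdots F_R$ is a nonzero polynomial modulo $p$ of degree $2R < p$, so it does not vanish on all of $\mathbb F_p^n$. By Theorem \ref{thm1}, there is thus an $\bx \equiv \bx_0 \pmod M$ with $Q_i(\bx) = c_ip_i$ for every $i$, where the $p_i$ are primes.

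Consider the Hilbert symbols $(D_i, Q_i(\bx))_v$. If $v \in \mathcal P$ or $v = \infty$, the symbol equals $(D_i, Q_i(\bx_v))_v = 1$. If $v$ is a prime outside $\mathcal P \cup \{p_i\}$, it equals $1$ because $v$ is odd and both entries are units. By the product formula, it also equals $1$ at $v = p_i$. The Hasse--Minkowski theorem now provides rational $\xi_i, \eta_i$ with $\xi_i^2 - D_i\eta_i^2 = Q_i(\bx)$. \qed

\end{document}
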